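\documentclass[reqno]{amsart}
\usepackage{amssymb,eucal}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\res}{\mathbin{\restriction}}
\DeclareMathOperator{\Hom}{Hom}
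\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\md}{mod}

\begin{document}

\title[Nonstable K-theory of exchange rings]{Labelled quiver
representations and nonstable K-theory of separative exchange
rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the realization problem for separative exchange rings: a
countable abelian monoid is isomorphic to $V(R)$, for some
separative exchange ring~$R$, if and only if it is a separative
conical refinement monoid. The ring can be taken to be a countable
algebra over any given countable field. For cancellative monoids we
remove all restrictions on the cardinality and on the field. Thus
the ordered $K_0$-groups of unital exchange rings with stable rank
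one are exactly the interpolation groups with order-unit, perforated
or not. The rings are obtained by localizing categories of quiver
representations that are labelled by elements of a monoid.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intr}

This paper determines the countable monoids that occur as the
nonstable K-theory of a \emph{separative exchange ring}. (For a
ring~$R$, we denote by $V(R)$ the monoid of equivalence classes of
idempotent matrices over~$R$. A unital ring~$R$ is an \emph{exchange
ring} if for each $x\in R$ there is an idempotent $e\in xR$ with
$1-e\in(1-x)R$; see \cite{Ara97} for the nonunital case. It is
\emph{separative} if $2x=x+y=2y$ implies $x=y$ in~$V(R)$.) Von
Neumann regular rings and C*-algebras of real rank zero are exchange
rings, and $V(R)$ is a conical refinement monoid for every exchange
ring~$R$ \cite{AGOP,Ara97}. The \emph{realization problem} asks, for
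each of these three classes of rings, whether $V(R)$ is subject to
any further constraint. It goes back to Goodearl~\cite{Good95}; see
also the survey~\cite{Ara09}.

The known positive answers mostly proceed by decomposing the monoid
into finitely generated building blocks. The model is the theorem of
Elliott~\cite{Elli} and Effros, Handelman, and Shen~\cite{EHS}, which
covers the countable conical refinement monoids that are
cancellative and unperforated. Goodearl, Pardo, and
Wehrung~\cite{GPW} and Pardo and Wehrung~\cite{PW} used Cuntz algebras
in a similar way. The latter paper realizes the countable conical
refinement monoids that are semilattices of groups and satisfy an
embedding condition and a purity condition. Ara, Bosa, and
Pardo~\cite{ABP} realized all finitely generated conical refinement
monoids by regular rings, and this has recently been extended to
countable super adaptable monoids by Ara, Bosa, Cantier, Pardo, and
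Vilalta~\cite{ABCPV}. All these monoids are \emph{tame}, that is,
direct limits of finitely generated refinement monoids, so they are
separative and unperforated~\cite{AG15}. For the remaining,
\emph{wild}, monoids, the results that we know of concern particular
constructions, such as the unit-regular rings with torsion in~$K_0$
of~\cite{GoodT} and the examples of Ara and Goodearl~\cite{AG17}. On
the negative side, Wehrung~\cite{NonMeas} found a dimension group of
cardinality~$\aleph_2$ that comes from no regular ring.

We prove that \emph{every countable separative conical refinement
monoid is isomorphic to $V(R)$ for some exchange ring~$R$}
(Theorem~\ref{T:Sep}), and that \emph{so is every cancellative conical
refinement monoid, of any cardinality} (Theorem~\ref{T:Canc}). The
first result needs no tameness or unperforation assumption. The
second one describes the whole range of ordered~$K_0$ on exchange
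rings with stable rank one (Corollary~\ref{C:K0}). We do not settle
the problem for regular rings, for which the second result is false
by~\cite{NonMeas}. Nor do we treat non-separative monoids; realizing
any one of those would answer the Separativity Problem
of~\cite{AGOP} in the negative.

We do not decompose the monoid. Instead, we label modules over a
growing quiver by its elements, and we invert the maps whose kernel
and cokernel have trivial label. The exchange property is forced one
element at a time, by adjoining two new vertices. Adjoining generic
maps and inverting them is an idea of Bergman~\cite{Berg}, and
universal localization is the source of the exchange ring
in~\cite{AG17}. Section~\ref{S:Label} is modelled on Schofield's
description~\cite{Scho} of the projective modules over a universal
localization of a hereditary ring, although we prove directly what we
need.

The main difficulty is to find labels for the two new vertices. In
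the cancellative case a single Riesz interpolation does this, and
Section~\ref{S:Canc} can be read right after Section~\ref{S:Label}. In
the separative case we replace the monoid by a covering~$\tM$, which
records how two elements were identified. The required labels are
then provided by a decomposition result in~$\tM$, namely
Theorem~\ref{T:Dec}.

\section{Monoids, rings, and quivers}\label{S:Basic}

All monoids are abelian. In a monoid~$N$, we write $x\leq y$ if
$y\in x+N$, $x\propto y$ if $x\leq ny$ for some $n\geq1$, and
$x\asymp y$ if $x\propto y\propto x$. An \emph{order-unit} is an
element~$u$ with $x\propto u$ for all~$x$. Two elements are
\emph{associated} if they differ by a unit (i.e., an invertible
element), and $N_\red$ is the quotient of~$N$ by this congruence. We
say that $N$ is \emph{conical} if $0$ is its only unit. It is a
\emph{refinement monoid} if whenever $a_1+a_2=b_1+b_2$, there are
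$c_{ij}$ with $a_i=c_{i1}+c_{i2}$ and $b_j=c_{1j}+c_{2j}$. It is
\emph{separative} if $2x=x+y=2y$ implies $x=y$. By
\cite[Lemma~2.1]{AGOP}, this is equivalent to the rule
\begin{equation}\label{Eq:Sep}
(x+z=y+z,\quad z\propto x,\quad z\propto y)\ \Longrightarrow\ x=y.
\end{equation}
Part (iv) of the next lemma is a special case of the extension
theorem of~\cite{AGOP}.

\begin{lemma}[folklore]\label{L:Ref}
The following statements hold in any refinement monoid~$N$.
\begin{itemize}
\item[(i)] If $z\propto f$, then there is $z'\leq z,f$ with
$z'\asymp z$.
\item[(ii)] If $2h_1\leq g$ and $2h_2\leq g$, then there is
$h\asymp h_1+h_2$ with $2h\leq g$.
\item[(iii)] If $x+g=y+g$, then there are decompositions $x=r+x'$
and $y=r+y'$ with $x'+g=y'+g$ and $3x'\leq g$.
\item[(iv)] If $N_\red$ is separative, then so is~$N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). As $z$ is a sum of elements below~$f$, it suffices by induction
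to treat $z=z_1+z_2$ with $z_1,z_2\leq f$. Write $f=z_1+r$ and
$z_2=s+t$ with $s\leq z_1$ and $t\leq r$. Put $z'=z_1+t$.

(ii). Write $g=2h_1+r$ and $h_2=s_1+r_1=s_2+r_2$, where
$s_1+s_2\leq2h_1$ and $r_1+r_2\leq r$. Refining again, we get
$t\leq r_1,r_2$ with $h_2\leq s_1+s_2+t$. Put $h=h_1+t$.

(iii). Starting from $(x_0,y_0,g_0)=(x,y,g)$, refine three times:
\[
x_{i-1}=r_i+x_i,\quad y_{i-1}=r_i+y_i,\quad
g_{i-1}=x_i+g_i=y_i+g_i\qquad(i=1,2,3).
\]
As $3x_3\leq x_1+x_2+x_3\leq g$ and $g_3\leq g$, we may take $x'=x_3$
and $y'=y_3$.

(iv). In \eqref{Eq:Sep}, the element $z$ is a sum of common lower
bounds of~$x$ and~$y$, so we may assume that $z\leq x,y$. Choose a
refinement $x=r+x_1$, $y=r+y_1$, $z=x_1+z_1=y_1+z_1$. As $z_1\leq x$,
we have $z_1=t+t'$ with $t\leq r$ and $t'\leq x_1$. Removing $t$
from~$r$ and~$z_1$ and adding it to~$x_1$ and~$y_1$, we ensure that
$z_1\leq x_1$. Doing the same with~$y$, we get $z_1\leq y_1$ as well.
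As $N_\red$ is separative, $x_1=y_1+u$ for a unit~$u$. Then $z+u=z$,
and $z\leq y$ yields $x=y+u=y$.
\end{proof}

We fix a field~$k$. Our rings will arise as follows. Let $\cP$ be an
essentially small additive $k$-linear category in which idempotents
split and all endomorphism rings are exchange rings. Put
$R=\bigoplus\Hom(A,B)$, for $A,B$ in a skeleton of~$\cP$. Then $R$ is
a directed union of unital exchange rings, hence an exchange ring,
and $V(R)$ is the monoid of isomorphism classes of~$\cP$. If $[A]$ is
an order-unit of that monoid, then the same holds for $R=\End(A)$,
with $[1_R]=[A]$.

In all our quivers, only finitely many paths start at any given
vertex. For a quiver~$\Delta$, we denote by $\md\Delta$ the category of
finitely presented contravariant linear functors from the $k$-linear
path category of~$\Delta$ to vector spaces. We call its objects
\emph{modules}; submodules are also understood to be finitely
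presented. Each vertex is identified with the projective module that
it represents. For finite~$\Delta$, this is the category of
finite-dimensional modules over a finite-dimensional hereditary
algebra.

\begin{notation}\label{N:Sources}
Let $\Delta$ be finite and let $P_1,\dots,P_r$ be projective modules,
written as direct sums of vertices. We form a quiver~$\Delta'$ by
\emph{adjoining sources} $E_1,\dots,E_r$, with one arrow from~$E_i$ to
each summand of~$P_i$. A $\Delta'$-module~$G$ consists of an
\emph{underlying} $\Delta$-module~$X$ and linear maps
$\mu_i\colon\Hom(P_i,X)\to X_i$ to finite-dimensional spaces. We put
\[
K_i(G)=\ker\mu_i,\qquad m_i(G)=\dim\coker\mu_i.
\]
Taking each $\mu_i$ to be the identity gives a full exact embedding
$\md\Delta\subseteq\md\Delta'$, which preserves projectives.

A \emph{marked module} is a tuple $\bX=(X;q_1,\dots,q_r)$, where
$q_i\in\Hom(P_i,X)$. Its \emph{marks} are the nonzero~$q_i$. We
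identify $\bX$ with the $\Delta'$-module in which $\mu_i$ is the
projection onto $\Hom(P_i,X)/kq_i$. So $\bX$ is the cokernel of the
monomorphism $\bigoplus_{q_i\neq0}E_i\to X$ given by the composites
$E_i\to P_i\to X$. To \emph{erase} a mark is to replace it by~$0$. For
$X'\subseteq X$, the \emph{restriction} $\bX\res X'$ is $X'$ with those
marks whose image lies in~$X'$. It is a submodule of~$\bX$, with
quotient $(X/X';\ol q_1,\dots,\ol q_r)$, where the bar denotes the
induced map to~$X/X'$.
\end{notation}

By splitting off the cokernels of the~$\mu_i$, we see that a
submodule~$G'$ of $\bX\oplus\bigoplus_iE_i^{n_i}$, with underlying
module~$X'$, satisfies
\begin{equation}\label{Eq:Subs}
G'\cong(\bX\res X')\oplus\bigoplus\nolimits_iE_i^{m_i(G')}.
\end{equation}
Call a subquiver \emph{closed} if it contains all the arrows that
start at its vertices. Every quiver~$\Delta$ is the directed union of
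its finite closed subquivers~$\Delta_0$, and every inclusion between
those is obtained by repeatedly adjoining sources. Hence $\md\Delta$ is
the directed union of the full exact subcategories $\md\Delta_0$. In
particular, it is an abelian category with enough projectives, in
which submodules of projective modules are projective.

\section{Labellings and categories of fractions}\label{S:Label}

\begin{definition}\label{D:Label}
Let $N$ be a monoid. An \emph{$N$-labelling} over~$\Delta$ is a pair
$(\cG,\ell)$, where $\cG$ is a nonempty class of modules closed under
isomorphisms and submodules, and $\ell\colon\cG\to N$ satisfies
$\ell(0)=0$ and
\begin{equation}\label{Eq:Label}
\ell(X)+\ell(Z')=\ell(X')+\ell(Z)
\end{equation}
whenever $X'\subseteq X$ and $Z'\subseteq Z$ in~$\cG$ and
$X/X'\cong Z/Z'$. It is \emph{complete} if $\cG$ is closed under
extensions. A member of~$\cG$ is \emph{null} if its label is a unit.
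\end{definition}

Taking $Z'=0$ shows that $\ell$ is additive on short exact sequences
in~$\cG$. Conversely, if $\cG$ is closed under extensions, then
additivity implies \eqref{Eq:Label}. Indeed, the pullback of~$X$
and~$Z$ over their common quotient is an extension of~$X$ by~$Z'$, and
also of~$Z$ by~$X'$.

\begin{lemma}\label{L:Compl}
Let $(\cG,\ell)$ be a labelling, and let $\cF$ be the class of all
modules having a finite filtration with factors in~$\cG$. Then $\ell$
extends uniquely to a complete labelling $(\cF,\ell)$, called its
\emph{completion}.
\end{lemma}

\begin{proof}
Clearly $\cF$ is closed under submodules and extensions. Let
$0=X_0\subseteq\dots\subseteq X_n=X$ have factors $G_i\in\cG$. It
suffices to prove that $\sum_i\ell(G_i)$ depends only on~$X$. Let
$Y\subseteq X$ with $H=X/Y\in\cG$. The induced filtration of~$Y$ has
factors $G'_i\subseteq G_i$, and $G_i/G'_i\cong H_i/H_{i-1}$, where
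$H_i$ is the image of~$X_i$ in~$H$. Thus
$\ell(G_i)+\ell(H_{i-1})=\ell(G'_i)+\ell(H_i)$. By induction on~$j$,
\[
\sum_{i\leq j}\ell(G_i)=\sum_{i\leq j}\ell(G'_i)+\ell(H_j),
\qquad\text{for all }j\leq n.
\]
Take $j=n$, let $H$ be the top factor of a second filtration of~$X$,
and argue by induction on the length of that filtration.
\end{proof}

\begin{lemma}\label{L:Sat}
Let $(\cF,\ell)$ be a complete labelling, and let $\cF^+$ be the class
of all modules isomorphic to some $A/T$, with $A\in\cF$ and $T$ null.
The rule $\ell(A/T)=\ell(A)-\ell(T)$ defines a complete labelling
$(\cF^+,\ell)$. If $f\colon T\to B$ is a morphism in~$\cF^+$ with $T$
null, then $\ker f$ and $\im f$ are null and $\coker f\in\cF^+$. In
particular, the null members of~$\cF^+$ form an exact abelian
subcategory closed under extensions.
\end{lemma}

\begin{proof}
The rule is well defined by \eqref{Eq:Label}, and $\cF^+$ is closed
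under submodules. Consider an exact sequence
$0\to A/T\to X\to A'/T'\to0$. Pull it back to~$A'$, and lift the
result along the surjection $\Ext^1(A',A)\to\Ext^1(A',A/T)$. This
presents $X$ as the quotient of an extension of~$A'$ by~$A$ modulo an
extension of~$T'$ by~$T$. Hence $X\in\cF^+$ and $\ell$ is additive.

The labels of $\ker f$ and $\im f$ add up to a unit, so they are units.
If $B=A/T_0$, then the preimage of $\im f$ in~$A$ is null, so
$\coker f\in\cF^+$.
\end{proof}

\begin{definition}\label{D:Rich}
A complete $N$-labelling $(\cF,\ell)$ is \emph{rich} if the following
conditions hold.
\begin{itemize}
\item[(R1)] Every element of~$N$ is associated with some label.
\item[(R2)] If nonzero $A,B\in\cF$ have associated labels, then there
are monomorphisms $E\to A$ and $E\to B$, with the same domain, whose
cokernels are null.
\item[(R3)] If $Q\in\cF$ is the sum of nonzero submodules $U_1$
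and~$U_2$, then there are projective modules~$E_i$ and maps
$E_i\to U_i$ such that $E_1\oplus E_2\to Q$ is a monomorphism with null
cokernel.
\end{itemize}
\end{definition}

\begin{theorem}\label{T:Frac}
Suppose that there is a rich $N$-labelling over~$\Delta$. Then
$N_\red\cong V(R)$ for an exchange $k$-algebra~$R$ of cardinality at
most $|k|+|\Delta|+\aleph_0$. If $u$ is an order-unit of~$N_\red$, then
$R$ can be taken unital, with $[1_R]$ corresponding to~$u$.
\end{theorem}

\begin{proof}
Let $(\cF,\ell)$ be rich, and let $\cS$ be the class of morphisms
in~$\cF^+$ with null kernel and null cokernel. We use
Lemma~\ref{L:Sat} throughout. The exact sequence
\begin{equation}\label{Eq:Six}
0\to\ker f\to\ker gf\to\ker g\to\coker f\to\coker gf\to\coker g\to0
\end{equation}
shows that $\cS$ is closed under composition. The pushout~$t$ of
$s\in\cS$ along a morphism~$f$ of~$\cF^+$ has kernel $f(\ker s)$ and
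cokernel $\coker s$; so its target lies in~$\cF^+$, and $t\in\cS$. If
$fs=0$ with $s\in\cS$, then $\im f$ is null, so the projection~$t$ onto
$\coker f$ satisfies $t\in\cS$ and $tf=0$. Thus $\cS$ admits a calculus
of left fractions~\cite{GZ}. The localization $\cP=\cF^+[\cS^{-1}]$ is
additive and $k$-linear, its morphisms have the form $s^{-1}f$, and
$f$ vanishes in~$\cP$ if and only if $tf=0$ for some $t\in\cS$.

We first prove that $\ell$ induces an isomorphism from the monoid of
isomorphism classes of~$\cP$ onto~$N_\red$. The source and target of a
member of~$\cS$ have associated labels. Let $f\colon A\to B$ be a
morphism of~$\cF^+$ that is invertible in~$\cP$. Writing its inverse as
a fraction, we find $g\colon B\to C$ with $gf\in\cS$. Then $g$ is
invertible in~$\cP$, so repeating this gives $h$ and~$h'$ with
$hg,h'h\in\cS$. Now $\ker g$ is the kernel of a map $\ker hg\to C$, so
it is null. Likewise, $\ker h$ is null. By \eqref{Eq:Six} for the
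composite~$hg$, the module $\coker g$ is an extension of a submodule of
$\coker hg$ by a null module. Hence it lies in~$\cF^+$. Being an image
of $\coker gf$, it is null. So $g\in\cS$, and both $\ell(A)$ and
$\ell(B)$ are associated with~$\ell(C)$. Therefore isomorphic objects
of~$\cP$ have associated labels. The converse follows from~(R2), as
every object of~$\cP$ is isomorphic to a member of~$\cF$ and null
modules are zero in~$\cP$. Surjectivity is~(R1).

Next, let $x\in\End_\cP(A)$, with $x\neq0,1$. Write $x=s^{-1}f$, where
$f,s\colon A\to Y$. The pushout of~$f$ and~$s$ gives
$j,t\colon Y\to Q$ with $tf=js$ and $t\in\cS$. Thus
\[
x=(ts)^{-1}js,\qquad1-x=(ts)^{-1}(t-j)s,\qquad Q=\im j+\im(t-j).
\]
Write $Q=Q_0/T$ with $Q_0\in\cF$ and $T$ null, and apply (R3) to the
preimages in~$Q_0$ of $\im j$ and $\im(t-j)$. As the $E_i$ are
projective, the resulting maps $E_1\to Q$ and $E_2\to Q$ factor
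through~$j$ and~$t-j$, respectively. Hence there is an isomorphism
in~$\cP$ of the form
\[
\bigl(xa_1,\,(1-x)a_2\bigr)\colon E_1\oplus E_2\to A.
\]
Let $b_1$ and~$b_2$ be the components of its inverse. Then $e=xa_1b_1$
is an idempotent that splits through~$E_1$, and $1-e=(1-x)a_2b_2$. So
$\End_\cP(A)$ is an exchange ring. If $x$ is itself idempotent, then
$xe=e$ and $x(1-e)=0$, whence $x=e$. So idempotents split in~$\cP$, and
we obtain $R$ as in Section~\ref{S:Basic}.
\end{proof}

\section{Extending a labelling to marked modules}\label{S:Marked}

In this section $\Delta$ is finite, and we use
Notation~\ref{N:Sources}. We denote by $\Sub G$ the class of modules
that embed into a module~$G$.

\begin{definition}\label{D:FinType}
A labelling $(\cF,\ell)$ has \emph{finite type} if it is the completion
of a labelling $(\Sub G,\ell)$ with finite range. We then call
$\cG=\Sub G$ a \emph{base} of~$\cF$.
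\end{definition}

For any $Q\in\cF$, the submodules of $G\oplus Q$ have filtrations of
bounded length with factors in $\Sub G$. So $\Sub(G\oplus Q)$ is also a
base.

\begin{lemma}\label{L:Marked}
Let $(\cG,\ell)$ be an $N$-labelling. Let $\cM$ be a class of marked
modules whose underlying modules form the class~$\cG$, closed under
restricting and under erasing marks. Let $e_1,\dots,e_r\in N$, and let
$\lambda\colon\cM\to N$ satisfy the following conditions.
\begin{itemize}
\item[(M1)] $\lambda$ agrees with $\ell$ on modules without marks, and
erasing a mark~$q_i$ adds~$e_i$ to the value of~$\lambda$.
\item[(M2)] Let $\bX=(X;q_1,\dots,q_r)$ and $\bZ=(Z;p_1,\dots,p_r)$ be
in~$\cM$. If some isomorphism $X/X'\to Z/Z'$ carries $k\ol q_i$ onto
$k\ol p_i$ for all~$i$, then
\[
\lambda(\bX)+\lambda(\bZ\res Z')=\lambda(\bX\res X')+\lambda(\bZ).
\]
\end{itemize}
Then the rule
$\ell'\bigl(\bX\oplus\bigoplus_iE_i^{n_i}\bigr)
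=\lambda(\bX)+\sum_in_ie_i$
defines a labelling over~$\Delta'$.
\end{lemma}

\begin{proof}
The class of modules isomorphic to those in the rule is closed under
submodules, by \eqref{Eq:Subs}. Let $G$ and~$H$ be two modules as in
the rule, built on~$\bX$ and~$\bZ$. Let $G'\subseteq G$ and
$H'\subseteq H$ have underlying modules $X'$ and~$Z'$, and suppose that
both $G/G'$ and $H/H'$ are identified with a module~$F$. We shall prove
that
\begin{equation}\label{Eq:ToProve}
\lambda(\bX)+\lambda(\bZ\res Z')+\sum_iu_ie_i
=\lambda(\bX\res X')+\lambda(\bZ)+\sum_iv_ie_i,
\end{equation}
where $u_i=m_i(G)+m_i(H')$ and $v_i=m_i(G')+m_i(H)$. For $G'=H'=0$ this
shows that $\ell'$ is well defined, and then in general it is
\eqref{Eq:Label}.

Let $\alpha_i,\beta_i\in\set{0,1}$ be the dimensions of the subspaces
$k\ol q_i$ and $k\ol p_i$ of~$K_i(F)$, and put $\kappa_i=\dim K_i(F)$.
The Snake Lemma, applied to the maps~$\mu_i$, gives
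\[
m_i(G')\geq\kappa_i-\alpha_i,\qquad
m_i(G)=m_i(G')-(\kappa_i-\alpha_i)+m_i(F),
\]
and similarly for~$H$. Hence $u_i-\alpha_i=v_i-\beta_i$. So $u_i=v_i$
if $k\ol q_i=k\ol p_i$.

Suppose that $k\ol q_i\neq k\ol p_i$. If $\alpha_i=1$, then
$\kappa_i>\beta_i$, so $m_i(H')\geq1$. Thus in any case
$u_i\geq\alpha_i$, and therefore $v_i\geq\beta_i$. Erase $q_i$ if
$\alpha_i=1$, and erase~$p_i$ if $\beta_i=1$. This does not change
$\bX\res X'$ or $\bZ\res Z'$. By~(M1), it absorbs $\alpha_ie_i$ on the
left of \eqref{Eq:ToProve} and $\beta_ie_i$ on the right. Once this is
done for all such~$i$, the multiples of~$e_i$ on the two sides agree,
and (M2) applies.
\end{proof}

\begin{remark}\label{Rk:FinType}
Suppose that $\cG$ is a base of~$\cF$, that $\lambda$ has finite range,
and that, up to isomorphism, the members of~$\cM$ are the restrictions
of finitely many of them. Then the completion of~$\ell'$ extends
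$(\cF,\ell)$ and has finite type. All our applications are of this
kind.
\end{remark}

For the rest of this section, $(\cF,\ell)$ is an $N$-labelling of
finite type, $\cG$ is a base of~$\cF$, and $Q\in\cG$.

\begin{definition}\label{D:Adm}
Let $q\colon P\to Q$ be nonzero, with $P$ projective, and let $\cL(q)$
be the set of submodules of~$Q$ that contain $\im q$. A map
$c\colon\cL(q)\to N$ is \emph{admissible} if the following equations
hold for all $X'\subseteq X$ and $Z'\subseteq Z$ in~$\cG$ and every
isomorphism $\varphi\colon X/X'\to Z/Z'$.
\begin{itemize}
\item[(A1)] $c(X)+\ell(Z')=c(X')+\ell(Z)$, if $X,X'\in\cL(q)$.
\item[(A2)] $c(X)+c(Z')=c(X')+c(Z)$, if $X,X',Z,Z'\in\cL(q)$.
\item[(A3)] $c(X)+\ell(Z')=\ell(X')+c(Z)$, if $X,Z\in\cL(q)$,
$X',Z'\notin\cL(q)$, and $\varphi\ol q=\ol q$.
\end{itemize}
\end{definition}

As $\varphi$ may be rescaled, this is exactly condition (M2) for $r=1$,
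with $\lambda(X;q)=c(X)$ for $X\in\cL(q)$ and $\lambda(X;0)=\ell(X)$
for $X\in\cG$.

\begin{lemma}\label{L:Kernels}
Let $N$ be separative, and let $\pi,\pi'\colon A\to T$ be epimorphisms
with $A\in\cF$. If $\pi(\ker\pi')=\pi'(\ker\pi)$, then
$\ell(\ker\pi)=\ell(\ker\pi')$. This applies whenever $\pi$ and $\pi'$
agree on a submodule that they map onto~$T$.
\end{lemma}

\begin{proof}
Put $A_1=\ker\pi$, $A_2=\ker\pi'$, and $D=A_1\cap A_2$. By assumption
$A_1/D\cong A_2/D$, so $(A_1+A_2)/A_i\cong A_j/D$ for all
$i,j\in\set{1,2}$. By \eqref{Eq:Label}, the sum
$\ell(A_i)+\ell(A_j)=\ell(A_1+A_2)+\ell(D)$ does not depend on~$i$
and~$j$. Now use separativity. In the situation of the last sentence,
both $\pi(A_2)$ and $\pi'(A_1)$ are equal to $\im(\pi-\pi')$.
\end{proof}

In the next two lemmas $N$ is separative, and $q_i\colon P_i\to Q$
($i=1,2$) are nonzero maps from projective modules whose images~$U_i$
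satisfy $U_1+U_2=Q$. We put $\cL_i=\cL(q_i)$ and
\[
p(X,Y)=\ell(X\cap Y),\qquad\text{for all }(X,Y)\in\cL_1\times\cL_2.
\]

\begin{lemma}\label{L:Columns}
The map $p$ is admissible in each variable, and
\begin{equation}\label{Eq:Rect}
p(X,Y)+p(X',Y')=p(X,Y')+p(X',Y)
\end{equation}
for all $X,X'\in\cL_1$ and $Y,Y'\in\cL_2$.
\end{lemma}

\begin{proof}
For $X'\subseteq X$ in~$\cL_1$ and $Y\in\cL_2$ we have $X'+Y=Q$, so
$(X\cap Y)/(X'\cap Y)\cong X/X'$. Together with \eqref{Eq:Label}, this
gives (A1) and (A2) for $p(-,Y)$. For arbitrary $X,X'\in\cL_1$, it also
shows that each side of \eqref{Eq:Rect} is equal to
$p(X\cap X',Y)+p(X+X',Y')$.

In the situation of~(A3), let $A\subseteq X\oplus Z$ be the pullback
defined by~$\varphi$. It contains the diagonal copy of~$U_1$. The two
projections induce maps $\pi,\pi'\colon A\to Q/Y$, which agree on that
copy and map it onto~$Q/Y$. Further, $\ker\pi$ is an extension of
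$X\cap Y$ by~$Z'$, and $\ker\pi'$ is an extension of $Z\cap Y$ by~$X'$.
So (A3) for $p(-,Y)$ follows from Lemma~\ref{L:Kernels}. The other
variable is symmetric.
\end{proof}

\begin{lemma}\label{L:TwoSources}
Let $c_i\colon\cL_i\to N$ be admissible maps with finite range such
that $p(X,Y)=c_1(X)+c_2(Y)$ for all $X$ and~$Y$. Then $(\cF,\ell)$
extends to a labelling of finite type over~$\Delta'$ in which
$(Q;q_1,q_2)$ is null.
\end{lemma}

\begin{proof}
Put $e_1=c_2(Q)$ and $e_2=c_1(Q)$. Let $\lambda$ agree with~$\ell$
on~$\cG$, and put
\[
\lambda(X;q_1,0)=c_1(X),\qquad\lambda(Y;0,q_2)=c_2(Y),\qquad
\lambda(Q;q_1,q_2)=0,
\]
for $X\in\cL_1$ and $Y\in\cL_2$. As $c_1(X)+e_1=\ell(X)$ and
$c_2(Y)+e_2=\ell(Y)$, condition (M1) holds. We verify~(M2). It is
trivial if $X/X'=0$, and it follows from admissibility unless both
$q_1$ and $q_2$ occur among the marks of~$\bX$ and~$\bZ$. We exclude
these cases. Say that a mark \emph{survives} if it induces a nonzero
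map to the quotient. Each $q_i$ survives in both quotients or in
neither.

\emph{Case 1. No mark survives.} As $X'$ and $Z'$ are proper submodules
of~$Q$, neither $\bX$ nor $\bZ$ has two marks. By symmetry, we may
assume that $\bX$ has the mark~$q_1$ and $\bZ$ the mark~$q_2$. Then
$X,X'\in\cL_1$ and $Z,Z'\in\cL_2$, and we must prove that
$\ell(X\cap Z')=\ell(X'\cap Z)$. These two modules are the kernels of
the two epimorphisms from $X\cap Z$ onto $Z/Z'\cong X/X'$. As
$X'+Z'=Q$, each epimorphism is onto on the kernel of the other. So
Lemma~\ref{L:Kernels} applies.

\emph{Case 2. Exactly one mark survives, say~$q_1$.} We may assume that
$\bX$ has the mark~$q_2$, so $X=Q$ and $X'\in\cL_2$. Let
$\pi\colon Z\to Q/X'$ be the natural map, and let $\pi'$ be the
composite $Z\to Z/Z'\cong Q/X'$. After rescaling, they agree on~$U_1$,
which they map onto~$Q/X'$. If $\bZ$ also has the mark~$q_2$, then both
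maps vanish on~$U_2$; so $\pi=\pi'$ and $X'=Z'$, and the equation is
trivial. Otherwise it reads $\ell(Z')=c_2(X')+c_1(Z)=\ell(Z\cap X')$,
which holds by Lemma~\ref{L:Kernels}.

\emph{Case 3. Both marks survive.} Now $X=Z=Q$, and we must prove that
$\ell(X')=\ell(Z')$. We have epimorphisms $\pi,\pi'\colon Q\to T$ with
kernels $X'$ and~$Z'$, and nonzero scalars~$t_i$ with
$\pi'q_i=t_i\pi q_i$. If $t_1=t_2$, then $X'=Z'$. Let $t_1\neq t_2$. If
$u_i\in U_i$ and $\pi(u_1+u_2)=0$, then
$\pi'(u_1+u_2)=(t_1-t_2)\pi(u_1)$. This and the symmetric observation
give
\[
\pi'(\ker\pi)=\pi U_1\cap\pi U_2=\pi'U_1\cap\pi'U_2=\pi(\ker\pi'),
\]
so Lemma~\ref{L:Kernels} applies again.

We conclude by Lemma~\ref{L:Marked} and Remark~\ref{Rk:FinType}.
\end{proof}

For an abelian group~$B$, we denote by $B^\infty$ the monoid obtained
by adjoining to~$B$ an absorbing element~$\infty$.

\begin{lemma}\label{L:Lift}
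Suppose that $N=B^\infty$, and let $H$ be a subgroup of~$B$. Let
$q\colon P\to Q$ be as in Definition~\textup{\ref{D:Adm}}, with
$\ell(X)=\infty$ for all $X\in\cL(q)$. Let $d\colon\cL(q)\to B^\infty$
have finite range and be admissible modulo~$H$. Then $d+z$ is
admissible for some $z\colon\cL(q)\to H$ with finite range.
\end{lemma}

\begin{proof}
Adjoin one source~$E$, and apply Lemma~\ref{L:Marked} to the reductions
of~$\ell$ and~$d$ modulo~$H$, with $e=\infty$. We get a complete
$(B/H)^\infty$-labelling $(\cF',\ell')$ of finite type. Let
$\cN\subseteq\cN'$ be the categories of null members of~$\cF^+$
and~$(\cF')^+$. By Lemma~\ref{L:Sat}, they are abelian categories whose
objects have finite length. By \eqref{Eq:Subs}, a $\Delta'$-submodule of
$T\in\cN$ has the form $T_1\oplus E^m$ with $T_1\subseteq T$. If it is
null, then $m=0$, because $\ell'(E)=\infty$, and $T_1\in\cN$. Hence the
simple objects of~$\cN$ remain simple in~$\cN'$.

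Choose a set-theoretical section $\sigma\colon B/H\to B$. For a simple
object~$S$ of~$\cN'$, put $\nu(S)=\ell(S)$ if $S$ is isomorphic to an
object of~$\cN$, and $\nu(S)=\sigma\ell'(S)$ otherwise. By the
Jordan--H\"older Theorem, $\nu$ extends additively to~$\cN'$. Put
$\nu=\infty$ on the rest of~$(\cF')^+$. The middle term of a short exact
sequence in~$(\cF')^+$ is null if and only if both ends are, so $\nu$ is
a $B^\infty$-labelling. It extends~$\ell$ and it reduces to~$\ell'$.
Hence $X\mapsto\nu(X;q)$ is congruent to~$d$ modulo~$H$, and it is
admissible, as (A1)--(A3) are instances of \eqref{Eq:Label} for~$\nu$.

It remains to see that this map has finite range. Every simple object
of~$\cN$ is a composition factor of a null member of~$\cG$. So its label
is a difference of two elements of the finite set~$\ell(\cG)$. Likewise,
$\ell'$ takes finitely many values on the composition factors of the
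null submodules of $(Q;q)$. Thus so does~$\nu$, and those submodules
have bounded length.
\end{proof}

\section{A covering of a separative refinement monoid}\label{S:Cover}

In this section and the next, $M$ is a countable separative conical
refinement monoid. By a theorem of Wehrung
\cite[Theorem~4.8.9]{WBook}, every countable conical refinement monoid
is the monoid of equidecomposability types of a group acting on a
generalized Boolean algebra. In topological terms, there is a
group~$\Gamma$ acting by homeomorphisms on a zero-dimensional, locally
compact Hausdorff space~$\Omega$, with the following property. Let $C$
be the group of continuous, compactly supported maps $\Omega\to\ZZ$,
with positive cone~$C^+$. Then $M$ is isomorphic to the quotient
of~$C^+$ by the congruence generated by the pairs $(\gamma a,a)$, for
$\gamma\in\Gamma$ and $a\in C^+$.

We keep track of these identifications by $1$-chains, as is done for
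the index map of a topological full group~\cite{Matui}. Put
$\Phi=\ZZ\Gamma\otimes_\ZZ C$, and define $\partial\colon\Phi\to C$ by
$\partial(\gamma\otimes f)=\gamma f-f$. We view
$\psi=\sum_\gamma\gamma\otimes f_\gamma$ as a function on
$\Gamma\times\Omega$, and we put
$\supp\psi=\bigcup_\gamma\supp f_\gamma$.

\begin{definition}\label{D:Cover}
Let $\tM$ be the quotient of $C^+\times\Phi$ by the congruence generated
by the \emph{moves}
\[
(a+\gamma b,\,\psi)\longleftrightarrow(a+b,\,\psi+\gamma\otimes b),
\qquad\text{for }a,b\in C^+,\ \gamma\in\Gamma,\ \psi\in\Phi.
\]
For an orbit~$\omega$ of~$\Gamma$, put
$\Phi_\omega=\ZZ^{\Gamma\times\omega}$. For $x=[a,\psi]\in\tM$, put
\begin{gather*}
\xi(x)=a+\partial\psi,\qquad O(x)=\Gamma\cdot\supp a,\qquad
|x|_\omega=\sum_{t\in\omega}a(t)\leq\infty,\\
x_\omega=\begin{cases}
\psi\res(\Gamma\times\omega),&\text{if }|x|_\omega=0,\\
\infty,&\text{otherwise}.\end{cases}
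\end{gather*}
\end{definition}

All four quantities are unchanged by moves, and they depend additively
on~$x$, with $O(x+y)=O(x)\cup O(y)$ and $x_\omega\in\Phi_\omega^\infty$.
The units of~$\tM$ are the elements $[0,\psi]$, which we identify with
$\psi\in\Phi$. Thus $\tM_\red\cong M$. By compactness, $x\propto y$ if
and only if $O(x)\subseteq O(y)$.

\begin{lemma}\label{L:Cover}
The monoid $\tM$ is a separative refinement monoid. For all $x,y\in\tM$,
there is a compact set $K(x,y)\subseteq\Omega$ that meets exactly those
orbits~$\omega$ with $x_\omega\neq y_\omega$. For all $f\in\tM$,
\begin{equation}\label{Eq:Crit}
x+f=y+f\quad\Longleftrightarrow\quad
\xi(x)=\xi(y)\ \text{ and }\ K(x,y)\subseteq O(f).
\end{equation}
\end{lemma}

\begin{proof}
By refinement in~$C^+$, a move applied to a sum of two pairs can be
performed as one move on each summand. As $C^+\times\Phi$ has
refinement, so does~$\tM$. It is separative by Lemma~\ref{L:Ref}(iv).
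For $x=[a,\psi]$ and $y=[b,\chi]$, we may take
\[
K(x,y)=\bigl(\supp a\setminus O(y)\bigr)\cup
\bigl(\supp b\setminus O(x)\bigr)\cup
\bigl(\supp(\psi-\chi)\setminus O(x+y)\bigr).
\]
The right hand side of \eqref{Eq:Crit} says that $x+f$ and $y+f$ have
the same image under~$\xi$ and under each map $(-)_\omega$. So it
suffices to prove that these maps separate points. Suppose that they
agree at~$x$ and~$y$. Then $O(x)=O(y)$, and
$\psi-\chi=\sum_\gamma\gamma\otimes(f_\gamma-g_\gamma)$ with
$f_\gamma,g_\gamma\in C^+$ supported in~$O(x)$. Put
$w=[\sum_\gamma(f_\gamma+\gamma g_\gamma),0]$. Applying moves, and then
using $\xi(x)=\xi(y)$, we get
\[
x+w=\Bigl[a+\sum_\gamma(\gamma f_\gamma+g_\gamma),\,\chi\Bigr]
=\Bigl[b+\sum_\gamma(f_\gamma+\gamma g_\gamma),\,\chi\Bigr]=y+w.
\]
As $w\propto x$ and $w\propto y$, it follows from \eqref{Eq:Sep} that
$x=y$.
\end{proof}

The next two lemmas are the reason for passing from~$M$ to~$\tM$.

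\begin{lemma}\label{L:Directed}
Let $x_i,y_i,f_j\in\tM$, where $i$ ranges over a finite set and $j$ over
a finite nonempty set. If $x_i+f_j=y_i+f_j$ for all $i$ and~$j$, then
the $f_j$ have a common lower bound~$g$ such that $x_i+g=y_i+g$ for
all~$i$.
\end{lemma}

\begin{proof}
By \eqref{Eq:Crit}, there is a compact open set~$V$ with
$\bigcup_iK(x_i,y_i)\subseteq V\subseteq\bigcap_jO(f_j)$. Starting from
$[1_V,0]$ and applying Lemma~\ref{L:Ref}(i) once for each~$j$, we get a
common lower bound~$g$ with $V\subseteq O(g)$. Use \eqref{Eq:Crit} again.
\end{proof}

\begin{lemma}\label{L:Rect}
Let $(p_{ij})$ be a matrix over~$\tM$, indexed by nonempty sets, with
finitely many distinct entries. If $p_{ij}+p_{i'j'}=p_{ij'}+p_{i'j}$ for
all indices, then $p_{ij}=a_i+b_j$ for families $(a_i)$ and $(b_j)$ with
finite range.
\end{lemma}

\begin{proof}
Put $O^i=\bigcap_jO(p_{ij})$ and $O_j=\bigcap_iO(p_{ij})$. As
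$O(p_{ij})\subseteq O(p_{ij'})\cup O(p_{i'j})$ for all $i'$ and~$j'$, we
get $O(p_{ij})=O^i\cup O_j$. There are finitely many distinct
sets~$O_j$; let $J_0$ be a finite set of indices representing them.
Suppose that rows $i$ and~$i'$ agree on~$J_0$. Given~$j$, pick
$j_0\in J_0$ with $O_j=O_{j_0}$. All terms of the equation
$p_{ij}+p_{ij_0}=p_{i'j}+p_{ij_0}$ have the same set $O(-)$, so
$p_{ij}=p_{i'j}$ by \eqref{Eq:Sep}. Thus there are finitely many
distinct rows, hence finitely many distinct columns, and we may assume
that the matrix is finite. The case of one row or one column is trivial.

For two rows, we argue by induction on the number~$n$ of columns.
Suppose that $p_{ij}=a_i+b_j$ for $j<n$. Then
$(a_1+p_{2n})+b_j=(a_2+p_{1n})+b_j$ for all $j<n$. Remove the
element~$g$ given by Lemma~\ref{L:Directed} from each~$b_j$, and add it
to each~$a_i$. Now $a_1+p_{2n}=a_2+p_{1n}$. By refinement, $a_i=t+a'_i$
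and $p_{in}=a'_i+b_n$ for suitable $t$, $a'_1$, $a'_2$, and~$b_n$.
Replace $a_i$ by~$a'_i$, and $b_j$ by $b_j+t$ for $j<n$.

For $m>2$ rows, suppose that $p_{ij}=a_i+b_j$ for $i<m$. Then
$(p_{mj}+b_{j'})+a_i=(p_{mj'}+b_j)+a_i$ for all $i<m$ and all $j,j'$. By
Lemma~\ref{L:Directed}, after moving a common summand from the~$a_i$ to
the~$b_j$, we have $p_{mj}+b_{j'}=p_{mj'}+b_j$. The case of two rows
gives $b_j=t+b'_j$ and $p_{mj}=a_m+b'_j$. Replace $b_j$ by~$b'_j$, and
$a_i$ by $a_i+t$ for $i<m$.
\end{proof}

\begin{notation}\label{N:O2}
For $g\in\tM$, let $O_2(g)$ be the union of the orbits~$\omega$ with
$|g|_\omega\geq2$. For an orbit~$\omega$, let $H_\omega$ be the subgroup
of~$\Phi_\omega$ consisting of the finite sums
$\sum_jn_j\gamma_j\otimes\delta_{t_j}$ with
$\sum_jn_j(\delta_{\gamma_jt_j}-\delta_{t_j})=0$. Here $\delta_t$ is the
characteristic function of~$\set{t}$.
\end{notation}

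\begin{lemma}\label{L:Mass}
Let $g\in\tM$.
\begin{itemize}
\item[(i)] The set $O_2(g)$ is open, and each of its compact subsets is
contained in $O(h)$ for some~$h$ with $2h\leq g$.
\item[(ii)] If $|g|_\omega=1$ and $x+g=y+g$, then $x_\omega$ and
$y_\omega$ have the same image in $(\Phi_\omega/H_\omega)^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). Let $g=[a,\psi]$. If $|g|_\omega\geq2$, then $1_V+1_{\gamma V}\leq a$
for some $\gamma\in\Gamma$ and some compact open set~$V$ that
meets~$\omega$. So $O_2(g)$ is the union of the open sets $O(h)$ with
$2h\leq g$. This union is directed, by Lemma~\ref{L:Ref}(ii).

(ii). As $|x|_\omega+1=|y|_\omega+1$, we may assume that
$|x|_\omega=|y|_\omega=0$. In a sequence of moves witnessing $x+g=y+g$,
every first component has sum~$1$ over~$\omega$. So each move changes the
second component in at most one point of $\Gamma\times\omega$, and
$x_\omega-y_\omega$ has finite support. Restricting $\xi(x)=\xi(y)$
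to~$\omega$ shows that it belongs to~$H_\omega$.
\end{proof}

\section{Admissible decompositions}\label{S:Dec}

We now show that for labels in~$\tM$, the hypothesis of
Lemma~\ref{L:TwoSources} can always be met.

\begin{theorem}[Decomposition theorem]\label{T:Dec}
Let $(\cF,\ell)$ be an $\tM$-labelling of finite type, with base~$\cG$.
Let $Q\in\cG$, and let $q_1,q_2$ be nonzero maps from projective modules
to~$Q$, with $\im q_1+\im q_2=Q$. Then there are admissible maps
$c_i\colon\cL(q_i)\to\tM$ with finite range such that
$\ell(X\cap Y)=c_1(X)+c_2(Y)$ for all $X\in\cL(q_1)$ and
$Y\in\cL(q_2)$.
\end{theorem}

\begin{proof}
Put $\cL_i=\cL(q_i)$ and $p(X,Y)=\ell(X\cap Y)$. All maps on~$\cL_i$
below have finite range, and elements of~$\tM$ also denote constant
maps. We write each of the equations (A1)--(A3) for a map~$c$ in the form
$L(c)=R(c)$. As $\ell(\cG)$ is finite, only finitely many pairs
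$(L(c),R(c))$ occur. The two sides involve the same number of values
of~$c$, namely one or two. Hence, by \eqref{Eq:Crit},
\begin{equation}\label{Eq:Shift}
c+f\text{ is admissible}\quad\Longleftrightarrow\quad
L(c)+f=R(c)+f\text{ for all these pairs},
\end{equation}
for any $f\in\tM$. This condition depends on~$f$ only through~$O(f)$.

\begin{claim}\label{Cl:Gap}
There are $c\colon\cL_1\to\tM$, $d\colon\cL_2\to\tM$, and $g\in\tM$ such
that $c+g$ and $d+g$ are admissible and $p(X,Y)=c(X)+d(Y)+g$ for all $X$
and~$Y$.
\end{claim}

\begin{proof}[Proof of Claim]
By Lemmas~\ref{L:Columns} and~\ref{L:Rect}, we can write
$p(X,Y)=a(X)+b(Y)$, and $a+b(Y)$ is admissible for each~$Y$. By
\eqref{Eq:Shift} and Lemma~\ref{L:Directed}, we get $b=d+f$ for a
constant~$f$ such that $a+f$ is admissible. Now $d+(a(X)+f)$ is
admissible for each~$X$. In the same way, $a+f=c+g$ for a constant~$g$
such that $d+g$ is admissible.
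\end{proof}

Put $O_2=O_2(g)$. If $O_2=O(g)$, then Lemma~\ref{L:Mass}(i) lets us
share~$g$ between~$c$ and~$d$. On the orbits with $|g|_\omega=1$ this is
impossible. There we shall give $g$ to~$c$, and correct~$d$ by units. We
call a map $d'\colon\cL_2\to\tM$ \emph{admissible at~$\omega$} if
$L(d')_\omega=R(d')_\omega$ for all the equations. By
Claim~\ref{Cl:Gap}, the map~$d$ is admissible at every orbit
outside~$O(g)$.

\begin{claim}\label{Cl:Units}
There is $z\colon\cL_2\to\Phi$ such that $d+z$ is admissible at every
orbit outside~$O_2$, while $\supp z(Y)\subseteq O(g)$ and
$\supp\partial z(Y)\subseteq O_2$ for all~$Y$.
\end{claim}

\begin{proof}[Proof of Claim]
Write $g=[a,\psi]$ and put $S=\supp a$. The set $S_1=S\setminus O_2$ is
compact. An orbit meets~$S_1$ if and only if $|g|_\omega=1$, and then it
has exactly one point in~$S$.

Let $t\in S_1$, with orbit~$\omega$. For $Y\in\cL_2$ we have
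$\ell(Y)=p(Q,Y)\geq g$, so $\ell(Y)_\omega=\infty$. By \eqref{Eq:Shift}
and Lemma~\ref{L:Mass}(ii), the map $d(-)_\omega$ is admissible
modulo~$H_\omega$ for the labelling $\ell(-)_\omega$. By
Lemma~\ref{L:Lift}, it becomes admissible after adding some
$z_t\colon\cL_2\to H_\omega$. For each value of~$z_t$, fix an expression
$\sum_jn_j\gamma_j\otimes\delta_{\eta_jt}$ with $\eta_j\in\Gamma$. For a
compact open set $V\subseteq S$, define $z_{t,V}\colon\cL_2\to\Phi$ by
replacing each such expression with
\[
\sum\nolimits_jn_j\gamma_j\otimes1_{\eta_jV}.
\]
This chain is supported in~$O(g)$. Its restriction to the orbit of a
point $t'\in S_1$ is $\sum_jn_j\gamma_j\otimes\delta_{\eta_jt'}$ if
$t'\in V$, and zero otherwise.

We assert that for all $t'\in S_1$ close enough to~$t$, with
orbit~$\omega'$, each $\partial z_{t,S}(Y)$ vanishes on~$\omega'$ and
$d+z_{t,S}$ is admissible at~$\omega'$. First, if $\gamma t=t$, then
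$\gamma t'\in S$ for $t'$ close to~$t$, and so $\gamma t'=t'$. Thus the
coincidences among the finitely many points $\eta_jt$ and
$\gamma_j\eta_jt$ persist at~$t'$, which gives the first statement. Next,
let $K$ be the union of the finitely many compact sets
$K(L(d+z_{t,S}),R(d+z_{t,S}))$. It is contained in~$O(g)$ and it
misses~$\omega$. Cover it by finitely many translates~$\gamma S$. The
union~$K'$ of the corresponding sets $\gamma^{-1}K\cap S$ is compact and
meets the same orbits as~$K$. So $t\notin K'$, and the orbit of any
$t'\in S_1\setminus K'$ misses~$K$. This gives the second statement.

Cover $S_1$ by finitely many disjoint compact open sets
$V_i\subseteq S$, each contained in a neighborhood as above of some
$t_i\in S_1$. Then $z=\sum_iz_{t_i,V_i}$ is as required.
\end{proof}

Let $z_1,\dots,z_m$ be the distinct values of~$z$, and put $g_0=g$. We
construct $x_i,y_i,g_i\in\tM$, for $1\leq i\leq m$, such that
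\begin{gather}
g_{i-1}=x_i+g_i,\qquad O(g_i)=O(g),\qquad O_2(g_i)=O_2,
\label{Eq:gi}\\
x_i+g=y_i+g,\qquad(y_i)_\omega=(x_i+z_i)_\omega
\quad\text{for all orbits }\omega\text{ outside }O_2.\label{Eq:xiyi}
\end{gather}
Given $g_{i-1}$, write $\partial z_i=u-v$ with $u,v\in C^+$ supported
in~$O_2$, and put $x=[u,0]$ and $y=[v,z_i]$. By \eqref{Eq:Crit},
$x+g_{i-1}=y+g_{i-1}$. Lemma~\ref{L:Ref}(iii) gives $x=r+x_i$ and
$y=r+y_i$, with $x_i+g_{i-1}=y_i+g_{i-1}$ and $3x_i\leq g_{i-1}$. As
$O(g_{i-1})=O(g)$ and $r_\omega\neq\infty$ outside~$O_2$, we obtain
\eqref{Eq:xiyi}. Write $g_{i-1}=x_i+g_i$ with $2x_i\leq g_i$. On each
orbit, either $|g_i|_\omega=|g_{i-1}|_\omega$ or $|g_i|_\omega\geq2$, so
\eqref{Eq:gi} holds.

Put $s=\sum_ix_i$, so that $g=s+g_m$, and define
\[
d'(Y)=d(Y)+y_i+\sum_{j\neq i}x_j,\qquad\text{where }z(Y)=z_i.
\]
As $\xi(x_i)=\xi(y_i)$, we have $\xi\circ d'=\xi\circ(d+s)$. Since $d+g$
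is admissible, it follows that $\xi(L(d'))=\xi(R(d'))$ for all the
equations. Outside~$O_2$ we have $d'(Y)_\omega=(d(Y)+z(Y)+s)_\omega$, so
all the sets $K(L(d'),R(d'))$ lie in~$O_2$ by Claim~\ref{Cl:Units}. By
Lemma~\ref{L:Mass}(i), they lie in $O(h)$ for some~$h$ with $2h\leq g_m$.
By \eqref{Eq:Crit} and \eqref{Eq:Shift}, the map $c_2=d'+h$ is admissible.

Write $g_m=h+g'$ with $h\leq g'$. Then $O(g')=O(g)$, so $c_1=c+g'$ is
admissible. Finally, $x_i+g_m=y_i+g_m$ by \eqref{Eq:Crit}, and therefore
\[
c_1(X)+c_2(Y)=c(X)+d'(Y)+g_m=c(X)+d(Y)+s+g_m=p(X,Y).\qedhere
\]
\end{proof}

\section{Lifting separative monoids by exchange rings}\label{S:Sep}

\begin{theorem}\label{T:Sep}
Let $k$ be a countable field and let $M$ be a countable abelian monoid.
Then the following are equivalent:
\begin{itemize}
\item[(a)] $M$ is a separative conical refinement monoid.
\item[(b)] $M\cong V(R)$ for some separative exchange ring~$R$.
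\item[(c)] $M\cong V(R)$ for some countable separative exchange
$k$-algebra~$R$.
\end{itemize}
If these conditions hold and $u$ is an order-unit of~$M$, then the
algebra in~\textup{(c)} can be taken unital, with
$(M,u)\cong(V(R),[1_R])$.
\end{theorem}

\begin{proof}
(c)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(a) follows from
\cite[Proposition~1.5]{Ara97}. Assume~(a). As $\tM_\red\cong M$, it
suffices by Theorem~\ref{T:Frac} to construct a rich $\tM$-labelling over
a countable quiver. We first show that, given an $\tM$-labelling
$(\cF,\ell)$ of finite type, any one instance of (R1)--(R3) can be
satisfied in an extension of finite type obtained by adjoining sources.
Choose a base~$\cG$ containing the modules involved.

For (R1), apply Lemma~\ref{L:Marked} with $r=1$, $P_1=0$, and any
prescribed~$e_1$.

For (R2), let $\ell(B)=\ell(A)+v$, with $v$ a unit. Choose epimorphisms
from projective modules $P_A$ and~$P_B$ onto $A$ and~$B$. Extend them by
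zero to maps $q$ and~$p$ on $P_1=P_A\oplus P_B$. Let $\cM$ consist of
$(A;q)$, $(B;p)$, and the members of~$\cG$ without marks. Put
$e_1=\ell(A)$, $\lambda(A;q)=0$, and $\lambda(B;p)=v$. Then (M1) holds.
In~(M2), we may assume that $X/X'\neq0$ and that one of~$\bX$ and~$\bZ$
has a mark. As the marks are surjective, they induce nonzero maps to
nonzero quotients, so both modules have a mark. These marks vanish on the
same summand of~$P_1$, so $\bX=\bZ$. By surjectivity again, $X'=Z'$, and
the equation is trivial. Thus Lemma~\ref{L:Marked} applies, and the
monomorphisms $E_1\to A$ and $E_1\to B$ have null cokernels.

For (R3), choose maps $q_i$ from projective modules to~$Q$ with
images~$U_i$, and apply Theorem~\ref{T:Dec} and Lemma~\ref{L:TwoSources}.

Now start from the empty quiver. For (R1), it suffices to treat one
preimage in~$\tM$ of each element of~$M$. As $k$ is countable, each
labelling of finite type gives rise to countably many instances of (R2)
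and (R3), up to isomorphism. An instance, once satisfied, remains so in
all further extensions. By a diagonal enumeration, we obtain an
increasing sequence of labellings of finite type in which every instance
is eventually satisfied. Its union is a rich labelling over a countable
quiver.
\end{proof}

\begin{remark}\label{Rk:Examples}
A monoid in which $2x\leq x$ for all~$x$ is a semilattice of groups, so
it is separative. Hence, if C*-algebras are replaced by exchange rings,
both the embedding condition and the purity condition of~\cite{PW} can be
dropped. Theorem~\ref{T:Sep} applies as well to every countable tame
conical refinement monoid, and to every countable wild one that is
separative.
\end{remark}

\section{Exchange rings with stable rank one}\label{S:Canc}

For a cancellative monoid, a labelling is determined by the labels of the
vertices. Different steps of the construction then cannot interfere, and
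countability is no longer needed. The positivity condition used below is
a version, for partially ordered groups, of King's
semistability~\cite{King}.

\begin{theorem}\label{T:Canc}
Let $k$ be any field and let $M$ be any cancellative conical refinement
monoid. Then $M\cong V(R)$ for an exchange $k$-algebra~$R$ of cardinality
at most $|k|+|M|+\aleph_0$. If $u$ is an order-unit of~$M$, then $R$ can
be taken unital, with $(M,u)\cong(V(R),[1_R])$.
\end{theorem}

\begin{proof}
The monoid $M$ is the positive cone of a partially ordered abelian
group~$G$ with interpolation \cite[Chapter~2]{Gpoag}. Consider a
quiver~$\Delta$ with a \emph{weight} $\theta(E)\in M$ at each vertex~$E$.
By means of projective resolutions, $\theta$ extends to an additive map
$\md\Delta\to G$. Let $\cF$ be the class of modules~$A$ with
$\theta(A')\geq0$ for all submodules $A'\subseteq A$. Then $(\cF,\theta)$
is a complete $M$-labelling, and $\cF$ contains the projective modules. By
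\eqref{Eq:Subs}, passing from a closed subquiver to~$\Delta$ changes the
submodules of a module only by projective summands. So membership in~$\cF$
can be tested over any finite closed subquiver over which the module is
defined.

Consider an instance of (R2) or (R3), defined over a finite closed
subquiver. We satisfy it by adjoining weighted sources to that subquiver.
For~(R2), define $P_1$, $q$, and~$p$ as in the proof of
Theorem~\ref{T:Sep}, and give $E_1$ the weight $\theta(A)=\theta(B)$. By
\eqref{Eq:Subs}, both $(A;q)$ and $(B;p)$ are null.

For (R3), choose maps $q_i$ from projective modules to~$Q$ with
images~$U_i$. For all $X\in\cL(q_1)$ and $Y\in\cL(q_2)$, we have $X+Y=Q$,
so
\[
\theta(X)+\theta(Y)-\theta(Q)=\theta(X\cap Y)\geq0.
\]
As $\theta$ depends only on composition factors, it takes finitely many
values on the submodules of~$Q$. By interpolation, there is $e_1\in G$
such that
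\[
\theta(Q)-\theta(Y)\leq e_1\leq\theta(X),\qquad
\text{for all }X\in\cL(q_1)\text{ and }Y\in\cL(q_2).
\]
Put $e_2=\theta(Q)-e_1$. Taking $X=Y=Q$ shows that $e_1,e_2\geq0$. Give
$E_i$ the weight~$e_i$. The restriction of $(Q;q_1,q_2)$ to a
submodule~$X$ has weight $\theta(X)$ if it has no mark, $\theta(X)-e_i$ if
its only mark is~$q_i$, and~$0$ if it has both. All these weights are
nonnegative, so $(Q;q_1,q_2)$ is null by \eqref{Eq:Subs}.

Start with one isolated vertex of weight~$a$ for each $a\in M$. Adjoin new
sources for all instances of (R2) and (R3) at once, up to isomorphism, and
repeat this countably many times. The union carries a rich $M$-labelling
and has cardinality at most $|k|+|M|+\aleph_0$. Now apply
Theorem~\ref{T:Frac}.
\end{proof}

A unital exchange ring $R$ has stable rank one if and only if $V(R)$ is
cancellative~\cite{Yu}. In that case $V(R)$ is the positive cone
of~$K_0(R)$. Thus we get the following description.

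\begin{corollary}\label{C:K0}
Let $k$ be a field and let $(G,u)$ be a partially ordered abelian group
with order-unit. Then $(G,u)\cong(K_0(R),[1_R])$ for some unital exchange
$k$-algebra~$R$ with stable rank one if and only if $G$ has the Riesz
interpolation property.
\end{corollary}

\begin{corollary}\label{C:Simple}
In Theorems~\textup{\ref{T:Sep}} and~\textup{\ref{T:Canc}}, suppose that
$M\neq\set{0}$ and that every nonzero element of~$M$ is an order-unit.
Then the unital algebra~$R$ can be taken simple. In particular, every
nonzero simple interpolation group with order-unit is the ordered
$K_0$-group of a simple exchange algebra with stable rank one.
\end{corollary}

\begin{proof}
Every nonzero idempotent of~$R$ generates~$R$ as an ideal. If $x$ lies in
a proper ideal, then an idempotent $e\in xR$ with $1-e\in(1-x)R$ must be
zero, so $1-x$ is right invertible. Hence the Jacobson radical~$J$
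contains all proper ideals, and $R/J$ is a simple exchange ring. By
\cite[Proposition~1.4]{AGOP}, $V(R/J)\cong V(R)/V(J)=V(R)$.
\end{proof}

Wehrung~\cite{WLift} constructed an exchange ring of
cardinality~$\aleph_3$ whose monoid is the positive cone of a dimension
group and is not the monoid of any regular ring. Applying
Theorem~\ref{T:Canc} to the dimension group of~\cite{NonMeas} lowers that
cardinality.

\begin{corollary}\label{C:Al2}
There is a unital exchange ring~$R$ of cardinality~$\aleph_2$ such that
$V(R)$ is the positive cone of a dimension group and is not isomorphic to
$V(B)$ for any regular ring~$B$.
\end{corollary}

This bound is optimal, because every dimension group with order-unit of
cardinality at most~$\aleph_1$ comes from a locally matricial
algebra~\cite{GH}.

\begin{thebibliography}{99}

\bibitem{Ara97}
P. Ara, \emph{Extensions of exchange rings}, J. Algebra \textbf{197}
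(1997), 409--423.

\bibitem{Ara09}
P. Ara, \emph{The realization problem for von Neumann regular rings}, in:
Ring Theory 2007, World Scientific, 2009, 21--37.

\bibitem{ABCPV}
P. Ara, J. Bosa, L. Cantier, E. Pardo, and E. Vilalta, \emph{Super
adaptable graphs and the realization problem}, preprint (2026),
arXiv:2609.21420.

\bibitem{ABP}
P. Ara, J. Bosa, and E. Pardo, \emph{The realization problem for finitely
generated refinement monoids}, Selecta Math. (N.S.) \textbf{26} (2020),
Paper No.~33.

\bibitem{AG15}
P. Ara and K.\,R. Goodearl, \emph{Tame and wild refinement monoids},
Semigroup Forum \textbf{91} (2015), 1--27.

\bibitem{AG17}
P. Ara and K.\,R. Goodearl, \emph{The realization problem for some wild
monoids and the Atiyah problem}, Trans. Amer. Math. Soc. \textbf{369}
(2017), 5665--5710.

\bibitem{AGOP}
P. Ara, K.\,R. Goodearl, K.\,C. O'Meara, and E. Pardo, \emph{Separative
cancellation for projective modules over exchange rings}, Israel J. Math.
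\textbf{105} (1998), 105--137.

\bibitem{Berg}
G.\,M. Bergman, \emph{Coproducts and some universal ring constructions},
Trans. Amer. Math. Soc. \textbf{200} (1974), 33--88.

\bibitem{EHS}
E.\,G. Effros, D.\,E. Handelman, and C.-L. Shen, \emph{Dimension groups
and their affine representations}, Amer. J. Math. \textbf{102} (1980),
385--407.

\bibitem{Elli}
G.\,A. Elliott, \emph{On the classification of inductive limits of
sequences of semisimple finite-dimensional algebras}, J. Algebra
\textbf{38} (1976), 29--44.

\bibitem{GZ}
P. Gabriel and M. Zisman, \emph{Calculus of Fractions and Homotopy
Theory}, Springer, 1967.

\bibitem{Gpoag}
K.\,R. Goodearl, \emph{Partially Ordered Abelian Groups with
Interpolation}, Math. Surveys Monogr. \textbf{20}, Amer. Math. Soc., 1986.

\bibitem{Good95}
K.\,R. Goodearl, \emph{Von Neumann regular rings and direct sum
decomposition problems}, in: Abelian Groups and Modules (Padova, 1994),
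Kluwer, 1995, 249--255.

\bibitem{GoodT}
K.\,R. Goodearl, \emph{Torsion in $K_0$ of unit-regular rings}, Proc.
Edinburgh Math. Soc. \textbf{38} (1995), 331--341.

\bibitem{GH}
K.\,R. Goodearl and D.\,E. Handelman, \emph{Tensor products of dimension
groups and $K_0$ of unit-regular rings}, Canad. J. Math. \textbf{38}
(1986), 633--658.

\bibitem{GPW}
K.\,R. Goodearl, E. Pardo, and F. Wehrung, \emph{Semilattices of groups
and inductive limits of Cuntz algebras}, J. Reine Angew. Math.
\textbf{588} (2005), 1--25.

\bibitem{King}
A.\,D. King, \emph{Moduli of representations of finite-dimensional
algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem{Matui}
H. Matui, \emph{Homology and topological full groups of \'etale groupoids
on totally disconnected spaces}, Proc. London Math. Soc. \textbf{104}
(2012), 27--56.

\bibitem{PW}
E. Pardo and F. Wehrung, \emph{Semilattices of groups and nonstable
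K-theory of extended Cuntz limits}, K-Theory \textbf{37} (2006), 1--23.

\bibitem{Scho}
A. Schofield, \emph{Universal localisations of hereditary rings}, preprint
(2007), arXiv:0708.0257.

\bibitem{NonMeas}
F. Wehrung, \emph{Non-measurability properties of interpolation vector
spaces}, Israel J. Math. \textbf{103} (1998), 177--206.

\bibitem{WLift}
F. Wehrung, \emph{Lifting defects for nonstable $K_0$-theory of exchange
rings and C*-algebras}, Algebr. Represent. Theory \textbf{16} (2013),
553--589.

\bibitem{WBook}
F. Wehrung, \emph{Refinement Monoids, Equidecomposability Types, and
Boolean Inverse Semigroups}, Lecture Notes in Math. \textbf{2188},
Springer, 2017.

\bibitem{Yu}
H.-P. Yu, \emph{Stable range one for exchange rings}, J. Pure Appl.
Algebra \textbf{98} (1995), 105--109.

\end{thebibliography}

\end{document}
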